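\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Mbar}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\wt}{\operatorname{wt}}
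\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sm}{\mathrm{sm}}

\title{On Non-Abelian Gromov--Witten Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define $K$-theoretic Gromov--Witten invariants for the classifying stack of any connected complex reductive group $G$, extending work of Frenkel, Teleman and Tolland for $\CC^*$ and of Halpern-Leistner and Fernandez Herrero for $GL_N$. The main result is that admissible complexes on a completion of the stack of $G$-bundles have coherent direct image on $\Mbar$, although the completion is neither separated nor of finite type. For a simple adjoint group we also show, using an affine version of Vinberg's degeneration, that the completion can be taken to be a smooth moduli stack of torsion-free sheaves of Lie algebras, with normal crossings boundary.
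\end{abstract}

\maketitle

\section{Introduction}

A map from a curve to the classifying stack $BG$ is a principal $G$-bundle, so the Gromov--Witten invariants of $BG$ ought to be indices on the stack of bundles. The classes to be integrated are tensor products of three kinds of factors: a positive power of the determinant line bundle $L$, the fibers $\ev_i^*U$ of associated bundles at the marked points, and the cohomology complexes $\Ind(U)$ of associated bundles. On a fixed smooth curve Teleman and Woodward \cite{TW} proved that these \emph{admissible} classes have a finite index, and computed it by a deformation of the Verlinde formula. A Gromov--Witten invariant, however, is a class on $\Mbar$, and so the curve has to be allowed to acquire nodes. If $G$ is simply connected and there are no factors $\Ind(U)$ one can use conformal blocks \cite{TUY}. In general one needs a completion of the stack of bundles over $\Mbar$, and a finiteness theorem for it.

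In the Abelian case both were supplied by Frenkel, Teleman and Tolland \cite{FTT}. A line bundle on a nodal curve is obtained by gluing two fibers of a bundle on the normalization. The gluing parameter can run off to $0$ or $\infty$, and one adds these limits. The resulting stack is still far from proper, and the main theorem of \cite{FTT} is that the index is well defined nonetheless.

For a non-Abelian group the gluing parameter must be allowed to vary in a compactification of $G$. For $GL_N$ this leads to the bundles on semistable curves of Gieseker, Nagaraj--Seshadri and Kausz \cite{Gi,NS,Ka}, and for these the finiteness theorem was recently proved by Halpern-Leistner and Fernandez Herrero \cite{HH}. For general $G$, Martens and Thaddeus realized the toroidal compactifications as moduli of bundles on chains of lines \cite{MT1}. They then identified them, by means of the Vinberg monoid, with the non-Abelian symplectic cuts of the cotangent bundle of the compact group \cite{MT2}. Completions over a one-parameter family of curves with one node were constructed by Solis \cite{So2} and Balaji \cite{Ba}. An approach through torsion-free sheaves is due to Faltings \cite{Fa} for the orthogonal and symplectic groups, and to Schmitt and Mu\~noz Casta\~neda \cite{Sc,MS} in general; Wilson \cite{Wi} relates it to conformal blocks in types $A$ and $C$. A moduli space for $SL_N$, directed at the same problem, is announced in \cite{HHIS}. As far as we know, finiteness over $\Mbar$ has remained open beyond the general linear groups.

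Our purpose is to prove it for every connected reductive group. We consider a class of smooth completions $\pi:\cY\to\Mbar$, which we call models, and show in Theorem \ref{main} that complexes such as
\begin{equation}\label{invariant}
R\pi_*\Big(L^{k}\otimes\bigotimes_{i=1}^n\ev_i^*U_i\otimes\bigotimes_j\Ind(U'_j)\Big),\qquad k>0,
\end{equation}
have bounded coherent cohomology, for arbitrary representations $U_i$ and $U'_j$. Roots of $L$ are allowed as well. The complex (\ref{invariant}) does not depend on the model, and for $GL_N$ the Gieseker stack is one.

The proof has two steps. In the first we evaluate the sections of a torsion-free sheaf at $M$ points of the curve, as Seshadri did for vector bundles \cite{Se}, and so map a bounded part of the stack to the quotient of a Grassmannian by $G^M$. The new point is that this map is a closed immersion not only over the semistable locus, but over the whole locus where the instability is at most a prescribed constant. In the second step we use Teleman's analysis of the unstable strata \cite{Te} to see that the cohomology of such a piece is coherent, and stops changing once the constant is large. The pieces depend on many choices, but different choices give interleaved systems of open sets, and that is enough. In contrast to \cite{FTT,HH}, no stratification of the whole stack has to be constructed.

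In general the models are obtained by resolving singularities. For a simple adjoint group there is a distinguished one, which is a moduli stack of torsion-free sheaves of Lie algebras on the stable curve itself (Theorem \ref{smooth}). The lack of such an analogue of torsion-free sheaves is discussed in \cite{Fa} and in the introduction of \cite{Ba}. The local structure comes from Vinberg's degeneration \cite{Vi}, applied to the loop algebra. For $\mathfrak{sl}_2$, near a node $xy=t$, one factors $t=u_0u_1$ and takes the sum of ideals
$$(x,u_0)\oplus\cO\oplus(x,u_1),$$
whose summands play the roles of the two root spaces and the Cartan subalgebra. In general $t=\prod u_i^{n_i}$, where the $n_i$ are the marks of the affine Dynkin diagram.

The paper is organized as follows. Section \ref{prelim} introduces the stacks and the admissible classes, and Section \ref{finite} proves finiteness. Section \ref{adjoint}, which does not depend on Section \ref{finite}, treats adjoint groups. In Section \ref{compare} we compare with Gieseker bundles and with the universal symplectic cut. Two auxiliary results, on lattices and on unstable strata, are placed in Appendices \ref{lattices} and \ref{strata}. We do not address the gluing axioms for the invariants.

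\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}\label{notation}

We work over $\CC$ and assume $2g-2+n>0$. Let $G$ be a connected reductive group with maximal torus $T$. Fix a faithful representation $V$ of dimension $r$ with an invariant non-degenerate symmetric form $b$, for instance $U\oplus U^*$ with $U$ faithful. Then $G\subset SL(V)$. The weights $\chi$ of $V$, always counted with multiplicity, span $\ft^*$ and are symmetric under $\chi\mapsto-\chi$. For a rational cocharacter $\lambda$ we put $|\lambda|^2=\sum\chi(\lambda)^2$, and we write $V^{\lambda>s}$ for the sum of its weight spaces of weight greater than $s$.

The smooth locus of a family of curves $C$ is denoted by $C^{\sm}$, and the components of a fiber are indexed by $v$. A \emph{chart} is an affine scheme $S$, \'etale over $\Mbar$, together with a sum $H_0$ of $d_0$ sections of $C^{\sm}\to S$ which meets every component of every fiber. Charts cover $\Mbar$. The letter $A$ stands for a constant, depending only on $G,V,g,n$ and $d_0$, which may grow from line to line.

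We shall use the canonical reduction of a $G$-bundle $P$ on a smooth projective curve \cite[\S10]{AB}, \cite{RR}, in the following form. Its type is a dominant rational cocharacter $\gamma$, and the Harder--Narasimhan slopes of $E=P\times^GV$ are the $\chi(\gamma)$. Suppose $\mu$ is dominant and is killed by every root that kills $\gamma$. Then the $V^{\mu>s}$ define subbundles $E^{>s}$, and $E/E^{>s}$ is an iterated extension of semistable bundles whose slopes, counted with rank, are the $\chi(\gamma)$ with $\chi(\mu)\leq s$. Recall also that a semistable bundle of rank $\rho$ and slope $s$ has $h^0\leq\rho\,(s+1)_+$, where $s_+=\max(s,0)$.

\subsection{$G$-sheaves}

Choose $d\geq3$ such that the invariants of $V^{\oplus r}$ are generated in degree at most $d$. Let $\tau$ be a basis, containing $b$, of the invariant multilinear forms on $V$ of degree at most $d$. Pulling back $\tau$ embeds $\operatorname{End}(V)/\!\!/G$ as a closed subvariety in the space of all such collections of forms, and $GL(V)/G$ is the part of it where $b$ is non-degenerate.

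\begin{definition}
A \emph{$G$-sheaf} on a family of nodal curves $C$ is a coherent sheaf $F$, flat over the base and with torsion-free fibers, together with multilinear forms $\tau$ with values in $\cO_C$, such that
\begin{enumerate}
\item $b$ induces an isomorphism $F\cong\mathcal{H}om(F,\cO_C)$;
\item \'etale locally on $C^{\sm}$, the pair $(F,\tau)$ is isomorphic to $(V\otimes\cO,\tau)$.
\end{enumerate}
\end{definition}

On $C^{\sm}$ we thus have $F=P\times^GV$ for a $G$-bundle $P$. These are essentially the honest singular bundles of \cite{Sc,MS}.

The $G$-sheaves form an algebraic stack $\cS$, locally of finite type over $\Mbar$. Indeed, torsion-free sheaves of rank $r$ on every component form such a stack, the forms are parametrized by an affine scheme over it, and (1) is an open condition. Given (1), condition (2) asks that a certain closed subscheme of $C^{\sm}$ be all of $C^{\sm}$. This is a closed condition on the base, since it can be tested on the infinitesimal neighborhoods of local sections through each component.

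Over smooth curves $\cS$ is the smooth stack $\Bun_G$ of all $G$-bundles. We denote by $\cX=\cX_V$ the reduced closure of $\Bun_G$ in $\cS$, and put
$$L=\det R\Gamma(C,F)^{-1}.$$

\subsection{Limits of bundles}

Let $R=\CC[[\varpi]]$. Every $\CC$-point of $\cX$ is the special point of a map $\Spec R\to\cX$ whose generic point lies in $\Bun_G$. These maps are described by the following lemma, whose method is familiar from \cite{Fa,So2,Ba}.

\begin{lemma}\label{limit}
Let $C$ be a nodal curve over $R$ with smooth generic fiber, let $j$ be the inclusion of the complement of finitely many closed points, and let $P$ be a $G$-bundle on this complement. Then $F=j_*(P\times^GV)$ is the unique $G$-sheaf on $C$ extending $P$. At a node $xy=\varpi^e$ its completion is isomorphic to that of
\begin{equation}\label{localform}
\bigoplus_{\chi}\ \bigoplus_{m\in\mathbb{Z}}\ R\,\varpi^{(-\chi(\lambda)-me)_+}\,x^m\,V_\chi\ \subset\ V\otimes R[x^{\pm1}],
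\end{equation}
where the $V_\chi$ are the weight spaces and $\lambda$ is a cocharacter of $T$. One may move $\lambda/e$ by the Weyl group and by any cocharacter.
\end{lemma}

\begin{proof}
On the normal surface $C$, a sheaf is flat with torsion-free fibers exactly when it is reflexive. This gives uniqueness, and shows that the forms extend to $F$ and satisfy (1). A $G$-bundle on the punctured spectrum of a two-dimensional regular local ring extends uniquely \cite[Th\'eor\`eme 6.13]{CS}, which gives (2).

At a node, pass to the cyclic cover $\CC[[x',y']]$, where $x=x'^e$, $y=y'^e$ and $\varpi=x'y'$. The pull-back of $P$ extends to a $\mu_e$-equivariant bundle, and this is determined by the action $\mu_e\to G$ on its closed fiber. Up to conjugacy the action is the restriction of a cocharacter of $T$, which can be changed in the manner stated. Therefore $F$, the module of invariants, is topologically spanned by the $x'^iy'^jV_\chi$ with $i,j\geq0$ and $i-j\equiv\chi(\lambda)$ modulo $e$. Writing $i-j=\chi(\lambda)+me$ and changing the trivialization by $\lambda(x')$ we obtain (\ref{localform}).
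\end{proof}

Let $F$ be a $\CC$-point of $\cX$, let $\widetilde C$ be the normalization of its curve, and let $\Sigma\subset\widetilde C$ be the pre-image of the nodes. In (\ref{localform}) we can keep $\lambda/e$ in a fixed bounded set. Hence $P$ extends to a bundle $\widetilde P$ on $\widetilde C$ such that $E=\widetilde P\times^GV$ satisfies
\begin{equation}\label{sandwich}
E(-q\Sigma)\subset F\subset E(q\Sigma),
\end{equation}
where $q$ depends only on $G$ and $V$. We choose such an extension, let $\gamma_v$ be its type on the component $v$, and put $\sigma(F)=\max\chi(\gamma_v)$. Given a chart and an integer $s\geq0$, let $\cX^s\subset\cX_S$ be the open substack where $H^1(F(sH_0))=0$. The $\cX^s$ are quasi-compact, increase with $s$, and exhaust $\cX_S$.

\begin{lemma}\label{size}
If $F\in\cX^s$ then $\sigma(F)\leq A(s+1)$. If a line bundle has degree at least $A(\sigma(F)+1)$ on every component, then its tensor product with $F$ is globally generated and has no $H^1$.
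\end{lemma}

\begin{proof}
The smallest slope of $E$ is $-\sigma(F)$. If $F\in\cX^s$ then $H^1(E(q\Sigma+sH_0))=0$ by (\ref{sandwich}), and Riemann--Roch for the last Harder--Narasimhan quotient gives the first claim. For the second, let $p$ be a point of $C$. The sheaf $\mathfrak{m}_pF$ contains $E(-q\Sigma-p)$ or $E(-(q+1)\Sigma)$ with finite colength, according as $p$ is smooth or a node. After twisting, these bundles have all slopes greater than $2g-2$, so the twist of $\mathfrak{m}_pF$ has no $H^1$.
\end{proof}

\subsection{Models and admissible complexes}\label{models}

\begin{definition}
A \emph{model} is a smooth algebraic stack $\cY$ with a morphism $\cY\to\cX$ which is projective over every quasi-compact open substack, and which identifies a dense open substack of $\cY$ with $\Bun_G$. We write $\pi:\cY\to\Mbar$ for the projection.
\end{definition}

Since resolution of singularities can be made to commute with smooth morphisms \cite{Wl}, models exist, even with normal crossings boundary, and any two are dominated by a third. A morphism of models $f$ has $Rf_*\cO=\cO$, so pulling back a perfect complex along $f$ does not change its direct image on $\Mbar$.

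\begin{lemma}\label{flatten}
For every representation $U$ there is a model on which $P\times^GU$ extends to a flat family $F_U$ of torsion-free sheaves.
\end{lemma}

\begin{proof}
Let $V'=V\oplus U\oplus U^*$, and use for it a degree bound at least $d$. The projections onto the summands are given by invariant bilinear forms, so a $G$-sheaf for $V'$ splits as $F\oplus F_U\oplus F_{U^*}$. We obtain a representable morphism $\cX_{V'}\to\cX_V$. It is quasi-compact by Lemma \ref{size}, because a bound on $\sigma(F)$ bounds the $\gamma_v$. It is separated, because over a discrete valuation ring a flat family of torsion-free sheaves is determined by its restriction to the complement of the nodes of the special fiber. It is then proper by Lemma \ref{limit}, since the valuative criterion may be tested with generic points in a dense open substack. Lemma \ref{mono} below, applied to $V'$, provides a relatively ample line bundle. Any model for $V'$ therefore has the required property.
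\end{proof}

The same argument shows that models for two different choices of $V$ and $d$ are dominated by a common one. For each representation $U$ we now have the bundles $\ev_i^*U$, obtained by restricting $P\times^GU$ to the marked points, and, on a suitable model, the perfect complex $\Ind(U)=R\Gamma(C,F_U)$.

Let $y$ be a $\CC$-point of a model and $\lambda$ a cocharacter of its automorphism group. As the curve is stable, $\lambda$ acts trivially on it. It acts on $P$, over the component $v$, through a conjugacy class of cocharacters $\lambda_v$ of $G$.

\begin{definition}\label{admissible}
A perfect complex $\cE$ on $\cY$ is \emph{moderate} if, for all $y$ and $\lambda$, the weights of $\lambda$ on $H^*(\cE|_y)$ are bounded in absolute value by a fixed multiple of $\max|\lambda_v|$. A line bundle $\cL$ has \emph{positive level} if
$$\cL^{k}\cong L^{k'}(-B)\otimes\mathcal{M},$$
where $k,k'>0$, the line bundle $\mathcal{M}$ is moderate, and $B\geq0$ is a divisor with normal crossings support and multiplicities less than $k$. A complex is \emph{admissible} if it has the form $\cL\otimes\cE$ with $\cL$ and $\cE$ as above.
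\end{definition}

Moderate complexes are closed under tensor products, duals, cones and summands. The $\ev_i^*U$ are moderate. So is $\Ind(U)$, since $F_U$ is torsion-free and hence only carries weights of the $\lambda_v$ on $U$. Thus the integrand in (\ref{invariant}) is admissible.

The divisor $B$ is there to accommodate roots of $L$. If a line bundle on $\Bun_G$ has $k$-th power $L^{k'}$, up to a line bundle from $\Mbar$, then its rational sections with regular $k$-th power form an extension of positive level on any model with normal crossings boundary. For a simple, simply connected group every positive level is therefore covered.

\section{A finiteness theorem for the index}\label{finite}

\subsection{Evaluation at many points}

Fix a chart $S$ and a number $c>0$. We choose first an integer $h$, large in terms of $c$, and then a multiple $M$ of $d_0$, large in terms of $h$; how large will be clear from the proofs. Put
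$$H=hH_0,\qquad N=r(hd_0+1-g),$$
so that $N$ is the Euler characteristic of $F(H)$. After passing to an \'etale cover of $S$ we can find disjoint sections $p_1,\dots,p_M$ of $C^{\sm}\setminus H_0$, with at least $M/d_0$ of them on each component of each fiber. Let $D$ be their sum. A \emph{framing} of a $G$-sheaf is a trivialization of $P$ along $D$.

The group $G^M$ acts on the Grassmannian $\Gr$ of $N$-dimensional subspaces $W\subset V^M$. For a rational cocharacter $\lambda=(\lambda_j)$ of $G^M$ we put
$$\|\lambda\|^2=\frac1M\sum_j|\lambda_j|^2,$$
and we let $\wt(\lambda,W)$ be the least weight of $\lambda$ occurring in the Pl\"ucker vector of $W$. In terms of the filtration $W^{>s}=W\cap\bigoplus V^{\lambda_j>s}$,
\begin{equation}\label{integral}
\wt(\lambda,W)=\int_0^\infty\big(N-\codim W^{>s}-\codim W^{>-s}\big)\,ds .
\end{equation}
For $0\leq a\leq c$ let $\Gr^a$ be the open set where $\wt(\lambda,W)\leq a\|\lambda\|$ for all $\lambda$; thus $\Gr^0$ is the semistable locus. Let $\cU^a\subset\cX_S$ be the open substack where $H^1(F(H))=0$ and where evaluation along $D$, in any framing, embeds $H^0(F(H))$ as a point of $\Gr^a$. Let $\widetilde\cU^a\to\cU^a$ be the $G^M$-bundle of framings.

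\begin{lemma}\label{mono}
On the stack of framed $G$-sheaves for which $F(H)$ is globally generated and has no $H^1$, evaluation defines a monomorphism to $S\times\Gr$. The pull-back of $\cO(1)$ is $L$, up to a line bundle from $S$. In particular this stack is a quasi-projective scheme on which $L$ is ample.
\end{lemma}

\begin{proof}
Since $M$ is large, a section of $\cO(eH)$ with $e\leq d$ is determined by its restriction to $D$, after any base change. Let $W=H^0(F(H))$. If $w\in W$ vanishes on $D$, then $b(w,w')=0$ for all $w'\in W$, and so $w=0$. The morphism is therefore defined.

The subbundle $W\subset V^M$ determines all the sections $\tau(w_1,\dots,w_e)$ of $\cO(eH)$. In particular it determines the map $W\otimes\cO_C\to W^*\otimes\cO_C(2H)$ given by $b$, whose image is $F(H)$. It thus determines $F$, its forms and its framing, up to unique isomorphism. Finally, $\det W$ differs from $L^{-1}$ by the determinant of $F(H)|_H$, which comes from $S$ because $G\subset SL(V)$.
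\end{proof}

\subsection{Estimates for the instability}

The next two lemmas compare the $\cU^a$ with the $\cX^s$. It is essential that their constants do not depend on $c$, $h$ or $D$.

\begin{lemma}\label{upper}
There is a constant $A$ such that $\cX^s\subset\cU^{A(s+1)}$ whenever $A(s+1)\leq c$.
\end{lemma}

\begin{proof}
Let $F\in\cX^s$ be framed. By Lemma \ref{size}, $F(H)$ is globally generated and has no $H^1$. Given $\lambda$, call $p_j$ good if $|\lambda_j|^2\leq2d_0\|\lambda\|^2$. Each component carries at least $M/(2d_0)$ good points, so evaluation at the good points is injective on $W=H^0(F(H))$, as in Lemma \ref{mono}.

By Lemma \ref{size} we can choose a set $J$ of good points such that $H-J$ has degree at most $A(s+1)$ on each component and $H^1(F(H-J))=0$. Then $W\to V^J$ is onto, and its kernel has dimension at most $A(s+1)$. Hence, in eigenbases for the $\lambda_j$, some non-zero Pl\"ucker coordinate of $W$ involves all the coordinates at $J$ and at most $A(s+1)$ others, all at good points. The former have total weight zero, and so $\wt(\lambda,W)\leq A(s+1)\|\lambda\|$.
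\end{proof}

For the converse we must also allow the framing to degenerate. For a cocharacter $\nu$ of $T$, the limit of the graph of $\nu(\varpi)$ is
\begin{equation}\label{relation}
\Gamma_\nu=\big\{(w,w')\in V^{\nu\geq0}\times V^{\nu\leq0}\ \big|\ w\text{ and }w'\text{ agree in weight }0\big\}.
\end{equation}
This depends only on the signs of the $\chi(\nu)$. It is preserved by those pairs, in the two opposite parabolic subgroups defined by $\nu$, which have the same Levi component.

\begin{lemma}\label{key}
Let $F$ be a framed $\CC$-point of $\cX_S$, let $W\in\Gr^a$ with $a\leq c$, and let $f:W\to H^0(F(H))$ be linear. Suppose that for each $j$ the pairs $(w_j,f(w)(p_j))$, for $w\in W$, all lie in one $G\times G$-translate of $\Gamma_{\nu_j}$. Then $\sigma(F)\leq A(a+1)$, the map $f$ is an isomorphism, and every $\nu_j$ is zero.
\end{lemma}

\begin{proof}
We may take the $\nu_j$ from a fixed finite set, so that $|\nu_j|\leq A$. Moving $W$ by $G^M$ and changing the framing, we may assume that the translates are the $\Gamma_{\nu_j}$ themselves. Using the stabilizer of $\Gamma_{\nu_j}$ and the Bruhat decomposition, we may further assume that the canonical reduction of $\widetilde P$ at $p_j$ is fixed by $T$.

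We first bound $\sigma(F)$, which we can suppose positive. Put
$$h_v=\deg_v(H+q\Sigma)+1,\qquad \epsilon=\min\Big(1,\ \max_{v,\chi}\frac{\chi(\gamma_v)}{h_v}\Big).$$
Then $h\leq h_v\leq Ah$ and $r\sum h_v-N\leq A$. Choose a dominant rational cocharacter $\mu_v$, killed by the roots that kill $\gamma_v$, such that
$$\chi(\mu_v)=\frac{\chi(\gamma_v)}{h_v}\ \text{ if }\ |\chi(\gamma_v)|\leq h_v,\qquad \chi(\mu_v)\geq1\ \text{ if }\ \chi(\gamma_v)>h_v .$$
This system of linear equations and inequalities has the solution $\gamma_v/h_v$. Its matrix belongs to a finite list and its constant terms are at most $1$ in absolute value, so Cramer's rule on a minimal face gives a solution of bounded size. We may therefore assume $|\mu_v|\leq A\epsilon$. Let $s_0=\max\chi(\mu_v)$, so that $\epsilon=\min(1,s_0)$.

The $\mu_v$ define subbundles $E^{>s}$ as in Section \ref{notation}. At a point $p_j$ of the component $v$, their fibers are the $V^{\mu_j>s}$ for a Weyl conjugate $\mu_j$ of $\mu_v$. We test $W$ against
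$$\zeta_j=\mu_j+2s_0\nu_j,\qquad\text{for which}\qquad\|\zeta\|\leq A\epsilon .$$
Let $s<s_0$, and suppose that $f(w)$ is a section of $E^{>s}(H+q\Sigma)$. The components of $w_j$ with $\chi(\nu_j)<0$ vanish, those with $\chi(\nu_j)>0$ have $\zeta_j$-weight at least $s_0$, and those with $\chi(\nu_j)=0$ are components of $f(w)(p_j)$. So $w$ lies in $W^{>s}$, taken with respect to $\zeta$. It follows that, for $s<\epsilon$,
\begin{equation}\label{codim}
\codim W^{>s}\ \leq\ h^0\big((E/E^{>s})(H+q\Sigma)\big)\ \leq\sum_{\chi(\mu_v)\leq s}h_v\big(1+\chi(\mu_v)\big)_+ .
\end{equation}

Consider now the integrand of (\ref{integral}). For $s>\epsilon$ it is non-negative, since (\ref{codim}) gives $W^{>-s}=W$. For almost all $s$ in $(0,\epsilon)$, pairing each $\chi$ with $-\chi$ in (\ref{codim}) gives
\begin{align*}
\codim W^{>s}+\codim W^{>-s}&\leq\ r\sum_vh_v-2\sum_{\chi(\mu_v)>s}h_v\min\big(1,\chi(\mu_v)\big)\\
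&\leq\ N+A-2h\epsilon .
\end{align*}
Hence
$$\epsilon\,(2h\epsilon-A)\leq\wt(\zeta,W)\leq a\|\zeta\|\leq Aa\epsilon,$$
and so $h\epsilon\leq A(a+1)$. As $h$ is large in terms of $c$, this forces $\epsilon<1$. Therefore $\sigma(F)\leq Ah\epsilon\leq A(a+1)$.

By Lemma \ref{size} we now have $h^0(F(H))=N$, so the kernel and the cokernel of $f$ have the same dimension $\kappa$. Let $J$ be the set of $p_j$ with $\nu_j\neq0$, and test $W$ against $\nu=(\nu_j)$. All of $W$ lies in non-negative weights, and $\ker f$ lies in weights at least $1$. Thus
\begin{equation}\label{kernel}
\kappa\leq\wt(\nu,W)\leq Ac\sqrt{|J|/M}.
\end{equation}
In particular $\kappa\leq Ac$. Since $h$ is large, Lemma \ref{size} shows that $H^0(F(H))$ maps onto the sum of the fibers at any $\kappa+1$ of the $p_j$. At each point of $J$ the image of $f$ maps into the proper subspace $V^{\nu_j\leq0}$. As this image has codimension $\kappa$, we must have $|J|\leq\kappa$. Now (\ref{kernel}) gives $M\kappa^2\leq A^2c^2\kappa$. Since $M$ is large, $\kappa=0$, and then $J$ is empty.
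\end{proof}

Taking all $\nu_j=0$, and $f$ inverse to evaluation, we see that $\sigma(F)\leq A(a+1)$ on $\cU^a$. Together with Lemmas \ref{size} and \ref{upper} this gives increasing functions $\alpha$ and $\beta$, independent of $c$, $h$ and $D$, such that
\begin{equation}\label{interleave}
\cU^a\subset\cX^{\alpha(a)}\ \text{ if }a\leq c,\qquad\qquad\cX^s\subset\cU^{\beta(s)}\ \text{ if }\beta(s)\leq c.
\end{equation}
We may assume that $\alpha(a)\geq a$ and $\beta(s)\geq s$.

\begin{proposition}\label{closed}
Evaluation is a closed immersion $\widetilde\cU^c\to S\times\Gr^c$.
\end{proposition}

\begin{proof}
On $\cU^c$ the sheaf $F(H)$ is globally generated, so the map is a monomorphism of finite type by Lemma \ref{mono}. It remains to verify the valuative criterion over $R=\CC[[\varpi]]$. We may assume that the curve is smooth over the fraction field $K$, and we may replace $K$ by finite extensions.

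So let $P$ be a framed bundle on $C_K$, let $W_K\subset V_K^M$ be the corresponding subspace, and put $W_R=W_K\cap V_R^M$. Assume that the reduction $W$ of $W_R$ lies in $\Gr^c$. Let $w=(w_1,\dots,w_N)$ be a basis of $W_R$, regarded as a tuple of sections on $C_K$.

Let $\phi$ belong to a fixed finite set of homogeneous generators for the invariants of $V^{\oplus N}$, and let $e$ be its degree. Then $\phi(w)$ is a section of $\cO(eH)$ on $C_K$ whose values along $D$ are integral. Since $M$ is large in terms of $h$, no non-zero section of $\cO(eH)$ on the special fiber vanishes on $D$. Hence $\phi(w)$ is regular on $C_R$.

A $G$-bundle on a curve over an algebraically closed field is generically trivial \cite[Theorem 1.9]{St}, so after extending $K$ we may regard $w$ as a tuple of vectors over the function field of $C_K$. Apply Lemma \ref{lattice} at the generic point of each component of the special fiber. After a further extension, $P$ extends over these points in such a way that the $w_i$ are regular there. Lemma \ref{limit} then gives a $G$-sheaf $F$ on $C_R$ with
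$$W_R\subset H^0(C_R,F(H)).$$

Choose any framing of $F$. At $p_j$ it differs from the given one by an element of $G(K)$, which lies in $G(R)\nu_j(\varpi)G(R)$ for some $\nu_j$ by the Cartan decomposition. Elements of $W_R$ have integral values in both framings. Reducing modulo $\varpi$, we therefore obtain a map $f$ which satisfies the hypothesis of Lemma \ref{key}. So all $\nu_j$ vanish, which means that the given framing extends over $R$. Moreover $f$ is an isomorphism, so the special fiber is a point of $\widetilde\cU^c$ lying over $W$.
\end{proof}

\subsection{Finiteness results}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $G$ be a connected reductive group, let $\pi:\cY\to\Mbar$ be a model, and let $\cL\otimes\cE$ be an admissible complex on $\cY$. Then the sheaves $R^i\pi_*(\cL\otimes\cE)$ are coherent, and all but finitely many of them vanish.
\end{theorem}

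\begin{proof}
We work over a chart $S$. For an open substack $\cU\subset\cX_S$, let $\mathbf{H}^i(\cU)$ denote the cohomology of $\cL\otimes\cE$ on the pre-image of $\cU$ in $\cY_S$. We claim that there is a number $a_0$, independent of $c$, $h$ and $D$, with the following property:
\begin{itemize}
\item[($*$)] for $a_0\leq a\leq c$, the restriction $\mathbf{H}^*(\cU^c)\to\mathbf{H}^*(\cU^a)$ is an isomorphism of finitely generated $\cO(S)$-modules.
\end{itemize}

By Proposition \ref{closed}, the smooth scheme $\cY\times_\cX\widetilde\cU^c$ is equivariantly projective over $S\times\Gr^c$. Taking a projective closure and resolving it equivariantly, we extend it to a smooth scheme $Z$, projective over $S\times\Gr$, with a relatively ample linearized bundle $\mathcal{B}$. Polarize $Z$ by $\cO(1)\otimes\mathcal{B}^{\epsilon}$, for a small rational $\epsilon>0$. Its Hilbert--Mumford weights differ from those of $\cO(1)$ by at most $\eta\|\lambda\|$, where $\eta$ tends to zero with $\epsilon$. The sets $\Gr^a$ jump at only finitely many values of $a$. So for small $\epsilon$ the pre-images of $\Gr^a$ and $\Gr^c$ are the sets $Z^{a+\eta}$ and $Z^{c+\eta}$ of Appendix \ref{strata}, and finite generation follows from Lemma \ref{window}.

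To obtain the isomorphism we check the hypothesis in the second part of that lemma. Let $\lambda$ fix a point $z\in Z^{c+\eta}$ and have Hilbert--Mumford weight greater than $(a+\eta)\|\lambda\|$. Then $\lambda$ acts on $L|_z$ with weight less than $-a\|\lambda\|$. At each $p_j$ on the component $v$, the cocharacter $\lambda_j$ is conjugate to $\lambda_v$, so that $|\lambda_v|\leq\sqrt{d_0}\,\|\lambda\|$. Hence the weights on $\cE|_z$ and on $\mathcal{M}|_z$ are bounded by a multiple of $\|\lambda\|$ which is independent of all choices.

There remains the divisor $B$. The quotient of $T_zZ$ by the tangent space to the orbit maps onto the sum of the normal lines to the branches of $B$. The normal lines of negative weight therefore all contribute to $\det N_z$, in the notation of Appendix \ref{strata}. As the multiplicities of $B$ lie between $0$ and $k$, the weight on $(\det N_z)^k\otimes\cO(-B)|_z$ is at most zero. Consequently all weights on $(\cL\otimes\cE)|_z\otimes\det N_z$ are negative once $a$ is at least some $a_0$ depending only on $\cL$, $\cE$ and $d_0$. This proves $(*)$.

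We now let $c$ grow. Put $s_1=\alpha(a_0)$, $a_1=\beta(s_1)$ and $s_2=\alpha(a_1)$, and let
$$I^i=\operatorname{im}\big(\mathbf{H}^i(\cX^{s_2})\to\mathbf{H}^i(\cX^{s_1})\big).$$
Given $s\geq s_2$, put $c=\beta(s)$ and $s'=\alpha(c)$. By (\ref{interleave}), over an \'etale cover of $S$ there is a chain
$$\cU^{a_0}\subset\cX^{s_1}\subset\cU^{a_1}\subset\cX^{s_2}\subset\cX^{s}\subset\cU^{c}\subset\cX^{s'} .$$
By $(*)$, both $\mathbf{H}^i(\cX^{s})$ and $\mathbf{H}^i(\cX^{s_2})$ map onto $\mathbf{H}^i(\cU^{a_1})$, which in turn injects into $\mathbf{H}^i(\cX^{s_1})$. So $I^i\cong\mathbf{H}^i(\cU^{a_1})\cong\mathbf{H}^i(\cU^c)$. We conclude that $\bigoplus I^i$ is finitely generated, that $\mathbf{H}^i(\cX^s)\to I^i$ is onto, and that the kernel of $\mathbf{H}^i(\cX^{s'})\to I^i$ maps to zero in $\mathbf{H}^i(\cX^s)$.

These three statements involve only quasi-compact stacks defined over $S$, whose cohomology commutes with flat base change. They therefore hold over $S$ itself. They say that the inverse system $\mathbf{H}^i(\cX^s)$ is pro-isomorphic to the constant system $I^i$. The Milnor sequence now gives $\mathbf{H}^i(\cX_S)=I^i$. The same $s_1$ and $s_2$ serve for every affine scheme \'etale over $S$, so $R^i\pi_*(\cL\otimes\cE)$ restricts on $S$ to the coherent sheaf defined by $I^i$.
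\end{proof}

\begin{corollary}\label{GW}
For every $k>0$ and all representations $U_i$ and $U'_j$, the complex (\ref{invariant}) is perfect on $\Mbar$ and independent of the model. For fixed $k$ and $U'_j$ its class defines a homomorphism
$$R(G)^{\otimes n}\longrightarrow K^0(\Mbar),$$
where $R(G)$ is the representation ring. Its derived fiber at a smooth curve is the cohomology of the same integrand on the stack of $G$-bundles on that curve.
\end{corollary}

\begin{proof}
Perfection follows from Theorem \ref{main}, since $\Mbar$ is smooth, and independence from Section \ref{models}. Restriction to a point of a chart is tensor product with a finite Koszul complex, so it commutes with $R\pi_*$. As $\pi$ is flat over smooth curves, the last statement follows.
\end{proof}

\begin{remark}
The rank of (\ref{invariant}) is thus the index studied in \cite{TW}. All topological types of bundles are included at once, even when there are infinitely many. The theorem also applies to Schur functors of the $\Ind(U)$, and to index complexes twisted by line bundles on the universal curve, since these are moderate.
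\end{remark}

\section{Adjoint groups and sheaves of Lie algebras}\label{adjoint}

In this section $G$ is simple and adjoint, of rank $l$. We take $V=\fg$ with the Killing form, and $d$ at least the Coxeter number. The forms $\tau$ then endow a $G$-sheaf with a Lie bracket, and extend the invariant polynomials of $\fg$ to it.

\subsection{The affine Vinberg degeneration}

Let $\alpha_0,\dots,\alpha_l$ be the simple affine roots, and let $\delta=\sum n_i\alpha_i$ be the basic imaginary root. Write $\fg[z^{\pm1}]=\bigoplus\fg_a$, where $a$ runs over the affine roots and zero, and split each $a$ into positive and negative parts, $a=a^+-a^-$. For a $\CC$-algebra $\Lambda$ and $u\in\Lambda^{l+1}$ we write $u^{\sum m_i\alpha_i}=\prod u_i^{m_i}$ and $t=u^\delta$. Define
\begin{equation}\label{vinberg}
F(u)=\bigoplus_a\ \Lambda\cdot\big(u^{a^-},u^{a^+}\big)\otimes\fg_a\ \subset\ (\Lambda\times\Lambda)\otimes\fg[z^{\pm1}].
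\end{equation}
This is Vinberg's degeneration of the diagonal, written for the loop algebra; its counterpart for the loop group is the embedding of Solis \cite{So1}.

The module $F(u)$ is free over $\Lambda$ and commutes with base change. Since $a\mapsto a^{\pm}$ is subadditive, it is a Lie algebra over
$$\cO(u)=\Lambda[x,y]/(xy-t),\qquad x=(1,t)z,\quad y=(t,1)z^{-1},$$
and all invariant forms take values in $\cO(u)$ on it. Under $T$ it splits into $\ft\otimes\cO(u)$ and one summand for each affine root $a$ with $0<a<\delta$. If $e_a$ spans $\fg_a$, this summand has generators and relations
\begin{equation}\label{generators}
X=(1,u^a)e_a,\quad X'=(u^{\delta-a},1)z^{-1}e_a,\qquad yX=u^aX',\quad xX'=u^{\delta-a}X .
\end{equation}
Away from $x=y=0$ it follows that $F(u)$ is a bundle with fiber $\fg$. From now on $\cO(u)$ and $F(u)$ are understood to be completed at the node.

For a proper subset $I\subset\{0,\dots,l\}$, let $\fg_I$ be the case $\Lambda=\CC$, with $u_i=1$ for $i\in I$ and $u_i=0$ otherwise. It is the fiber product of two opposite parahoric subalgebras over their common Levi quotient.

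\begin{definition}
A $G$-sheaf on a nodal curve over $\CC$ is \emph{balanced} if its completion at each node is isomorphic to some $\fg_I$.
\end{definition}

\subsection{Deformations}

By a deformation of $\fg_I$ over a local Artin algebra we mean a flat deformation $\cO$ of $\CC[[x,y]]/(xy)$, together with a $G$-sheaf $F$ over $\cO$ lifting $\fg_I$. We only consider tuples $u$ with $u_i=1$ for $i\in I$ and $u_i$ nilpotent for $i\notin I$.

\begin{lemma}\label{versal}
Let $\Lambda\to\bar\Lambda$ be a surjection of local Artin algebras, and let $(\cO,F)$ be a deformation over $\Lambda$. Any isomorphism of its reduction with $(\cO(\bar u),F(\bar u))$ lifts to an isomorphism of $(\cO,F)$ with $(\cO(u),F(u))$, for some lift $u$ of $\bar u$. Over the dual numbers, $u$ is determined by the deformation.
\end{lemma}

\begin{proof}
We may assume that the kernel $J$ is killed by the maximal ideal. Let $Q$ be the total ring of fractions of $\cO$, a product of two factors, one for each branch. As $G$ is smooth, the given trivialization lifts, and we can regard $F$ as a submodule of $\fg\otimes Q$.

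We first decompose $F$ under $T$. Choose an element of $\ft$ on which the roots take distinct values, and lift it to $\xi\in F$. Let $\phi:\fg\to\fg/\!\!/G$ be the quotient map. Its restriction to $\ft$ is \'etale at regular points, so $\phi(\xi)$, which is an $\cO$-point, comes from a lift $\xi'\in\ft\otimes\cO$ of the chosen element. Changing the trivialization by an element of $G(Q)$ that is trivial modulo $J$, we can move $\xi$ into $\ft\otimes Q$, and then $\xi=\xi'$. The eigenvalues of $\operatorname{ad}\xi$ have distinct residues, so $F$ is the sum of its intersections with the root spaces and with $\ft\otimes Q$. The derivative $d\phi_\xi$ takes values in $\cO^l$ on $F$, and maps $\ft\otimes\cO$ isomorphically onto $\cO^l$. Hence $F\cap(\ft\otimes Q)$ is contained in $\ft\otimes\cO$, and it equals $\ft\otimes\cO$ by Nakayama's lemma.

Next let $e_i,f_i,h_i$ be the Chevalley generators of the loop algebra. Lift $(1,\bar u_i)e_i$ and $(\bar u_i,1)f_i$ to elements $E_i$ and $F_i$ of the corresponding summands of $F$. Then $[E_i,F_i]=c_ih_i$, where $c_i\in\cO$ lifts $\bar u_i$. In $\fg_I$, for $m\geq1$, the brackets of the basis elements of weights $\alpha_i-m\delta$ and $-\alpha_i$, and of weights $\alpha_i$ and $m\delta-\alpha_i$, are $y^mh_i$ and $x^mh_i$. So by changing the lifts we can alter $c_i$ by any element of $J\cdot(x,y)$, and make it a constant $u_i\in\Lambda$. For $i\in I$ we divide $F_i$ by $u_i$, so as to have $u_i=1$.

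Define generators $e_i'$ and $f_i'$ of the two root spaces over $Q$ by requiring that $e_i'=E_i$ on the first branch, $f_i'=F_i$ on the second, and $[e_i',f_i']=h_i$. They lift $e_i$ and $f_i$, and
$$E_i=(1,u_i)e_i',\qquad F_i=(u_i,1)f_i' .$$
Acting by an element of $T(Q)$ that is trivial modulo $J$, we arrange that $e_i'=e_i$ for $i\geq1$. There is then a unique lift of $z$ to $Q$ for which also $e_0'=e_0$, and we use it to identify $Q$ with $\Lambda((z))\times\Lambda((z^{-1}))$.

The $e_i$ generate the positive part of the loop algebra and the $f_i$ generate the negative part. So $F$ contains all the summands in (\ref{vinberg}). It is open, hence closed, in $\fg\otimes Q$, and therefore contains $F(u)$. The two agree modulo $J$, so $F=F(u)$. Comparing their parts in $\ft\otimes Q$ gives $\cO=\cO(u)$.

Finally, over the dual numbers the class of the deformation depends linearly on $(u_i)_{i\notin I}$, so we need only show that these vanish when the deformation is trivial. Let $i\notin I$. If $\delta-\alpha_i$ is supported in $I$ then $u_i=t$, which vanishes because the node is not deformed. Otherwise the elements $X$ and $X'$ of (\ref{generators}), for $a=\alpha_i$, belong to a minimal set of generators of $F$. Then $u_i$ lies in the Fitting ideal generated by the entries of a minimal presentation of $F$. For a trivial deformation this ideal contains no non-zero constant.
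\end{proof}

\begin{theorem}\label{smooth}
The stack $\cX_\fg$ is open in $\cS$, and its $\CC$-points are exactly the balanced sheaves. It is smooth, and flat over $\Mbar$. At a sheaf which has type $I_p$ at the node $p$, there are formal coordinates in which the projection is given by
$$t_p=\prod_{i\notin I_p}u_{p,i}^{\,n_i},$$
where $t_p$ is the parameter smoothing $p$, and the other coordinates of $\Mbar$ pull back to further coordinates. In particular $\cX_\fg$ is a model with normal crossings boundary.
\end{theorem}

\begin{proof}
Let $F$ be balanced, on a singular curve $C$. Suppose that we are given a deformation of $(C,F)$ over $\bar\Lambda$, a lift of the curve to $\Lambda$, and lifts of the completions of the sheaf at the nodes. Then these extend to a lift of the sheaf. Indeed, the $G$-bundle on the affine curve $C^{\sm}$ lifts, so do its identifications with the local sheaves on the punctured branches, and the pieces glue. By Lemma \ref{versal} local lifts always exist, and any lifts of the nodes are realized by a lift of the curve \cite[\S1]{DM}. So $\cS$ is smooth at $F$.

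Consider a versal deformation of $(C,F)$. By Lemma \ref{versal}, its completion at $p$ is $F(u_p)$, for certain functions $u_{p,i}$ on the base. The ideals $(t_p)$ and $(u_p^\delta)$ agree, since both define the locus where the node persists. By the extension property above and the last statement of Lemma \ref{versal}, the $u_{p,i}$ with $i\notin I_p$ and the remaining coordinates of $\Mbar$ take arbitrary values on tangent vectors. They are therefore part of a coordinate system. Absorbing a root of a unit into one $u_{p,i}$ for each $p$, we get the stated formula, and with it flatness.

The formula shows that $\Bun_G$ is dense in $\cS$ near $F$, so $\cS$ and $\cX_\fg$ coincide there. Conversely, in Lemma \ref{limit} we can move $\lambda/e$ into the fundamental alcove. Then (\ref{localform}) is $F(u)$ with $u_i=\varpi^{e\alpha_i(\lambda/e)}$, so every $\CC$-point of $\cX_\fg$ is balanced.
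\end{proof}

\section{Comparison with Gieseker bundles and the universal cut}\label{compare}

\subsection{Gieseker bundles}

Let $G=GL(U)$ and $V=U\oplus U^*$. A $G$-sheaf is then the sum of a torsion-free sheaf $F_U$ and its dual. The stack of Gieseker bundles is smooth, and pushing forward to the stable curve defines a projective morphism from it to the stack of torsion-free sheaves \cite{NS,Ka,HH}. So it is a model.

By Serre duality, $L$ is the product of the inverse determinants of cohomology of $F_U$ and of $F_U\otimes\omega_C$. The weights of $\lambda$ on these two lines differ, up to sign, by $\sum_v\deg_v(\omega_C)\operatorname{tr}\lambda_v$. Hence $\det R\Gamma(F_U)^{-1}$ has positive level. Theorem \ref{main} therefore applies to products of its powers with evaluation bundles and copies of $\Ind(U)$, and recovers for these the finiteness results of \cite{FTT,HH}.

\subsection{The universal cut}

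Let $G$ be simple and adjoint, and let $V=\fg$. The $G\times G$-translates of the subspaces (\ref{relation}) make up the closure of the set of graphs of elements of $G$ in the Grassmannian of $\fg\oplus\fg$. This closure is the wonderful compactification \cite{DP}, which by \cite{MT2} is a universal symplectic cut $(T^*K)_P$, where $K$ is the compact form of $G$ and $P$ a suitable polytope.

Gluing two fibers of an adjoint bundle along $\Gamma_\nu$, with $\nu$ dominant, produces the algebra $\fg_I$, where $I$ is the set of simple roots of $G$ that kill $\nu$. The universal cut thus accounts for the types with $0\notin I$, which make up the branch $u_0=0$ of the boundary. Theorem \ref{smooth} shows that it is accompanied by one branch for each other vertex of the affine Dynkin diagram, in agreement with the one-parameter degenerations of \cite{So2,Ba}.

\appendix

\section{Lattices and invariants}\label{lattices}

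The following lemma was used in Proposition \ref{closed}. Its point is that the residue field need not be extended, so that no covering of the curve is required. Bruhat--Tits theory is used for a similar purpose by Balaji and Seshadri \cite{BS}.

\begin{lemma}\label{lattice}
Let $\cO$ be a discrete valuation ring containing $\CC$, with uniformizer $\varpi$ and fraction field $K$. Let $U$ be a representation of $G$, and let $w\in U\otimes K$ be a vector on which all invariant polynomials take values in $\cO$. Then, for some $e$, a $G(K(\varpi^{1/e}))$-translate of $w$ is integral.
\end{lemma}

\begin{proof}
Since $G$ is rational, its points over a valued field are dense in its points over the completion. So we may assume that $K$ is complete.

Let $Y$ be the closure of the orbit of $w$ in $U\times\Spec\cO$. Its image in $U/\!\!/G\times\Spec\cO$ is closed, and so contains the whole section defined by $w$. Hence $Y$ maps onto $\Spec\cO$, and it has a point over a finite extension of $\cO$ whose generic point lies in the orbit. Thus $w$ has an integral translate over some finite Galois extension $K'$.

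To a point $\xi$ of the standard apartment we attach the lattice of vectors $\sum w_\chi$ with $\operatorname{val}(w_\chi)+\chi(\xi)\geq0$ for all $\chi$. This assignment extends to the extended building of $G$ over $K'$, equivariantly for $G(K')$ and for the Galois group. The set $\Omega$ of points whose lattice contains $w$ is non-empty, closed and Galois-stable. It is convex, since it meets each apartment in a convex polyhedron. So it contains the circumcenter of a Galois orbit, which is a fixed point.

For a tamely ramified extension the fixed points form the building over $K$ \cite[2.6.1]{Ti}. After translating $w$ by $G(K)$ we may therefore assume that $\Omega$ meets the standard apartment. The intersection is a rational polyhedron, so it contains a point $\lambda/e$ with $\lambda$ a cocharacter. Then $\lambda(\varpi^{1/e})w$ is integral.
\end{proof}

\section{Cohomology along unstable strata}\label{strata}

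Let a reductive group $\Gamma$ act on a smooth scheme $Z$, projective over an affine scheme $S$ of finite type on which $\Gamma$ acts trivially. Fix an ample linearization and an invariant rational Euclidean norm on cocharacters. Let $\wt(\lambda,z)$ be minus the weight of $\lambda$ on the fiber of the linearization at $\lim_{t\to0}\lambda(t)z$. For $a\geq0$, let $Z^a$ be the set where $\wt(\lambda,z)\leq a\|\lambda\|$ for all $\lambda$. If $\lambda$ fixes $z$, let $N_z$ be the part of $T_zZ/T_z(\Gamma z)$ on which it has negative weights.

We recall the stratification of \cite[\S\S12--13]{Ki}. Each $Z^a$ is open, and is obtained from the semistable locus by adding finitely many smooth strata, each of them closed at the time it is added. A stratum has the form $\Gamma\times^{P_\lambda}Y$, where $P_\lambda$ is the parabolic subgroup of a cocharacter $\lambda$, and $Y$ is the bundle of affine spaces attracted to an open subset $Y_0$ of the fixed locus of $\lambda$. The quotient of $Y_0$ by the Levi subgroup exists as a good quotient, projective over $S$. The normal space to the stratum at $z\in Y_0$ is $N_z$, and the stratum lies outside $Z^a$ exactly when $\wt(\lambda,z)>a\|\lambda\|$.

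The next lemma is due to Teleman \cite[\S2]{Te}; see also \cite{TW}. We include the argument in order to fix the signs.

\begin{lemma}\label{window}
Let $\mathcal{F}$ be an equivariant perfect complex on $Z^c$. Then $H^*(Z^c,\mathcal{F})^\Gamma$ is finitely generated over $\cO(S)$. Let $a\leq c$, and suppose that all weights on $\mathcal{F}|_z\otimes\det N_z$ are negative whenever $\lambda$ fixes $z\in Z^c$ and $\wt(\lambda,z)>a\|\lambda\|$. Then restriction to $Z^a$ is an isomorphism on invariant cohomology.
\end{lemma}

\begin{proof}
The local cohomology of $\mathcal{F}$ along a stratum has an increasing filtration whose quotients are shifts of $\mathcal{F}\otimes\det N\otimes\operatorname{Sym}^jN$. To compute invariant cohomology we pass to $Y$, filter by the order of vanishing along $Y_0$, and use the Chevalley--Eilenberg complex of the nilradical $\mathfrak{n}$ of $P_\lambda$. The result is built from the Levi-invariant cohomology on $Y_0$ of
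$$\mathcal{F}\otimes\det N\otimes\operatorname{Sym}N\otimes\operatorname{Sym}T^*_{Y/Y_0}\otimes{\textstyle\bigwedge}\,\mathfrak{n}^* .$$
Only the part of $\lambda$-weight zero contributes. As $N$, $T^*_{Y/Y_0}$ and $\mathfrak{n}^*$ have negative weights, this part is a bounded coherent complex, and it vanishes if $\mathcal{F}\otimes\det N$ has negative weights too. Since $Y_0$ and $Z^0$ have good quotients which are projective over $S$, both statements follow by induction on the strata.
\end{proof}

\end{document}
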